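\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{ttt}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\ue{{\mathbf u}}
\def\ve{{\mathbf v}}
\def\ee{{\mathbf e}}
\def\FF{{\mathbf F}}
\def\e{\varepsilon}
\def\div{\mathop{\rm div}\nolimits}

\begin{document}

\title{Plane steady flows past an obstacle exist\\ as long as their eddies remain bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider stationary Navier--Stokes flow past a plane body of arbitrary shape, at an arbitrary Reynolds number. We prove that a Leray solution attains the prescribed velocity at infinity if and only if the flux carried by the closed streamlines of its approximations stays bounded. We deduce that the small solution of Finn and Smith belongs to a connected family of solutions along which the Reynolds number plus this flux is unbounded. Thus either the flow problem is solvable at every Reynolds number, or a bounded range of Reynolds numbers contains flows with arbitrarily large eddies. No symmetry or smallness is assumed. The second alternative is not excluded here.
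\end{abstract}

\section{Introduction}

Let $\Omega=\R^2\setminus K$ be an exterior domain. The obstacle $K$ consists of finitely many pairwise disjoint closed Jordan domains with smooth boundaries, and lies in the disk $B_{R_0}$, $R_0\ge1$, centered at the origin. A steady {\it flow past the obstacle} is a solution of
\begin{equation}\label{NS}
\left\{\begin{array}{r@{}ll}
-\Delta\ue+(\ue\cdot\nabla)\ue+\nabla p&{}=\mathbf0&\mbox{in }\Omega,\\
\div\ue&{}=0&\mbox{in }\Omega,\\
\ue&{}=\mathbf0&\mbox{on }\partial\Omega,\\
\ue(z)&{}\to\lambda\ee_1&\mbox{as }|z|\to\infty .
\end{array}\right.
\end{equation}
The viscosity is normalized to one, $\ee_1=(1,0)$, and $\lambda>0$ is the Reynolds number. The solvability of \eqref{NS} for all $\lambda$ has been open since the work of J.~Leray \cite{L}, and is one of the problems in V.I.~Yudovich's list \cite{Y}.

Leray first solved the problem in the bounded domains $\Omega_R=\Omega\cap B_R$:
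\begin{equation}\label{NSR}
\left\{\begin{array}{r@{}ll}
-\Delta\ue+(\ue\cdot\nabla)\ue+\nabla p&{}=\mathbf0&\mbox{in }\Omega_R,\\
\div\ue&{}=0&\mbox{in }\Omega_R,\\
\ue&{}=\mathbf0&\mbox{on }\partial\Omega,\\
\ue&{}=\lambda\ee_1&\mbox{for }|z|=R .
\end{array}\right.
\end{equation}
The Dirichlet integrals $D(\ue)=\int|\nabla\ue|^2$ of these solutions are bounded independently of $R$. Their weak limits as $R\to\infty$ are called {\it Leray solutions}. They satisfy \eqref{NS}$_{1,2,3}$ and are {\it $D$-solutions}, that is, they have a finite Dirichlet integral.

Building on the work of D.~Gilbarg and H.~Weinberger \cite{GW1,GW2} and of C.J.~Amick \cite{A}, M.~Korobkov, K.~Pileckas and R.~Russo proved that every $D$-solution tends uniformly to a constant vector $\ue_\infty$ at infinity \cite{KPR1}, and that no Leray solution vanishes identically \cite{KPR2}. They left open whether $\ue_\infty=\lambda\ee_1$, and even whether $\ue_\infty\neq\mathbf0$.

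For small Reynolds numbers the picture is complete. R.~Finn and D.R.~Smith \cite{FS} solved \eqref{NS} by a perturbation argument. M.~Korobkov and X.~Ren \cite{KR1,KR2} found $\lambda_1=\lambda_1(\Omega)>0$ with the following property:
\begin{equation}\label{small}
\parbox{0.82\textwidth}{\sl for $0<\lambda\le\lambda_1$, problem \eqref{NS} has exactly one $D$-solution, and the solutions of \eqref{NSR} converge weakly to it as $R\to\infty$.}
\end{equation}

In this paper we show that, for any $\lambda$, the condition at infinity can be lost in only one way: through the unlimited growth of a recirculation zone. We always extend $\ue$ by zero in $K$ and, in the case of \eqref{NSR}, by $\lambda\ee_1$ outside $B_R$. The stream function is then defined on the whole plane by $\nabla\psi=\ue^\perp=(-u_2,u_1)$, $\psi(0)=0$. Define the {\it eddy flux}
$$
H(\ue)=\sup\bigl\{\,|\psi(z)-\psi|_\Gamma|\ :\ \Gamma\mbox{ is a closed streamline and $z$ is enclosed by }\Gamma\,\bigr\},
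$$
with $H(\ue)=0$ if there are no closed streamlines. It is the largest flux circulating in one eddy.

\begin{ttt}\label{T1}
Let $R_k\to\infty$ and $\lambda_k\to\lambda>0$. Let $\ue_k$ solve \eqref{NSR} with $R=R_k$ and Reynolds number $\lambda_k$, and suppose that $\ue_k\rightharpoonup\ue$. The following statements are equivalent.
\begin{itemize}
\item[\rm(i)] $\ue(z)\to\lambda\ee_1$ as $|z|\to\infty$, that is, $\ue$ solves \eqref{NS}.
\item[\rm(ii)] $\|\ue_k-\ue\|_{L^\infty(\R^2)}+\|\nabla\ue_k-\nabla\ue\|_{L^2(\R^2)}\to0$.
\item[\rm(iii)] The stagnation points of all the $\ue_k$ lie in one bounded set.
\item[\rm(iv)] $\sup_kH(\ue_k)<\infty$.
\end{itemize}
If they hold, then the closed streamlines of all the $\ue_k$ lie in one bounded set, and $H(\ue_k)\to H(\ue)$.
\end{ttt}

The velocities $\ue_k$ are bounded by a constant $M$, so a closed streamline carrying a flux $h$ encloses a disk of radius $h/M$. Hence it is also equivalent to require that the areas enclosed by the closed streamlines be bounded.

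Theorem \ref{T1} implies that a Leray solution cannot miss the prescribed limit by a small amount. Let $\FF$ be the force exerted by the flow $\ue$ on the obstacle.

\begin{cor}\label{C1}
There is a universal constant $c_*>0$ such that every Leray solution, for every obstacle and every $\lambda$, satisfies
$$
\mbox{either}\quad\ue_\infty=\lambda\ee_1\qquad\mbox{or}\qquad\FF\cdot(\lambda\ee_1-\ue_\infty)\ge c_*\lambda^2 .
$$
\end{cor}

Our second theorem is an existence result without a smallness condition. Let $X$ be the space of bounded continuous fields on $\R^2$ with finite norm $\|\ue\|_{L^\infty}+\|\nabla\ue\|_{L^2}$.

\begin{ttt}\label{T2}
For every obstacle there is a connected set $\mathcal C\subset[\lambda_1,\infty)\times X$ of pairs $(\lambda,\ue)$ solving \eqref{NS} that contains the Finn--Smith solution at $\lambda=\lambda_1$, and on which $\lambda+H(\ue)$ takes all sufficiently large values. Put $\lambda^*=\sup\{\lambda:(\lambda,\ue)\in\mathcal C\}$. Then \eqref{NS} is solvable for all $0<\lambda<\lambda^*$, and one of the following holds:
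\begin{itemize}
\item[\rm(a)] $\lambda^*=\infty$;
\item[\rm(b)] $\lambda^*<\infty$, and $\mathcal C$ contains flows whose closed streamlines enclose arbitrarily large disks.
\end{itemize}
\end{ttt}

We do not prove an a priori bound for $H$. Alternative (b) is therefore not excluded, and the solvability of \eqref{NS} for all $\lambda$ remains open. The theorems show that such a bound is the only missing ingredient, and that Leray's method cannot succeed without it. For the circular cylinder, computations \cite{Fo} and formal asymptotics \cite{Ch} give an eddy of finite size at each Reynolds number, which corresponds to (a).

\medskip
{\bf Further historical remarks.} To my knowledge, the only earlier existence theorem for a general class of obstacles at large $\lambda$ is due to G.P.~Galdi (see \cite{G2}). It concerns symmetric bodies, and it assumes that \eqref{NS} with $\lambda=0$ has no nontrivial symmetric $D$-solution. This Liouville property is unproved and is not needed here. The estimates of \cite{KR2,GKR} give $\ue_\infty=\lambda\ee_1$ when $|\FF|/\lambda$ is small, while Corollary \ref{C1} puts no restriction on $\FF$. See \cite{G,KR3,KZ} for more on the state of the problem. In its form, Theorem \ref{T2} resembles the global theorems for water waves \cite{AT}, where a branch of solutions can end only at stagnation.

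\medskip
Let us outline the proof of the main implication (iv)$\Rightarrow$(i). It has three parts.

1) Rescaled to the unit disk as in \cite{KR2}, the $\ue_k$ converge to a $W^{1,2}$ solution of the Euler equations without closed streamlines. We show that this solution is constant, by integrating the curvature along the streamlines. This idea is due, for smooth flows, to Gui, Xie and Xu \cite{GXX} and to Gui, Wang, Xu and Yang \cite{GWXY}; see also \cite{HN,GLXX}.

2) The Bernoulli pressure $\Phi_k=p_k+\frac12|\ue_k|^2$ is almost constant along most streamlines, a principle that goes back to Amick \cite{A}. Under (iv), every point can be joined to a distant circle by a chain of such streamlines and of straight segments. This gives a power bound for the oscillation of $\Phi_k$ on all intermediate circles.

3) The momentum equation, averaged over circles, shows that the mean value of $(u_{k1}-iu_{k2})^2$ can change from one scale to the next only through this oscillation and the vorticity. The changes are therefore summable, and the limit at infinity is retained.

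\section{Notations and preliminaries}

We write $z=(x,y)$, $S_r=\partial B_r$, $\nabla^\perp=(-\partial_2,\partial_1)$, and $\bar\ue(r)$ for the mean value of $\ue$ over $S_r$. The vorticity $\omega=\partial_2u_1-\partial_1u_2=\Delta\psi$ and the Bernoulli pressure $\Phi=p+\frac12|\ue|^2$ satisfy
\begin{equation}\label{Ber}
\nabla\Phi=\omega\nabla\psi-\nabla^\perp\omega,\qquad\Delta\omega=\ue\cdot\nabla\omega
\end{equation}
in the flow domain. Solutions are smooth up to the boundary. So the extended field $\ue$ is locally Lipschitz, and by Sard's theorem almost every $c\in\R$ is a regular value of $\psi$ on $\R^2$. For such $c$, each component of $\{\psi=c\}$ is either a closed streamline or an unbounded curve.

We quote three known results.

\begin{lem}[\cite{GKR}, Theorem 7; \cite{KR3}, Corollary 4]\label{basic}
There is a universal constant $C$ with the following properties. If $\ue$ is a $D$-solution of \eqref{NS}$_{1,2}$ in the annulus $A=\{r_1<|z|<r_2\}$ and $m=\max\{|\bar\ue(r_1)|,|\bar\ue(r_2)|\}>0$, then
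$$
|\bar\ue(r_1)-\bar\ue(r_2)|\le C\Bigl(1+\frac1{r_1m}\Bigr)\|\nabla\ue\|_{L^2(A)} .
$$
If $\ue$ is a $D$-solution in the disk $B_r$, then $|\ue(0)-\bar\ue(r)|\le C\|\nabla\ue\|_{L^2(B_r)}$.
\end{lem}

\begin{lem}[\cite{Sa,Sm}; see \cite{KR2}, Section 4]\label{force}
A solution of \eqref{NSR} satisfies $D(\ue)=\FF\cdot\lambda\ee_1$. A $D$-solution of \eqref{NS}$_{1,2,3}$ with $\ue_\infty\ne\mathbf0$ satisfies $D(\ue)=\FF\cdot\ue_\infty$.
\end{lem}

\begin{lem}[\cite{BKK}]\label{MS}
Let $f\in W^{2,1}(B_2)$. For almost every $c$ the set $\{f=c\}$ is a finite disjoint union of $C^1$ curves. Each of them is a simple closed curve or a simple arc with endpoints on $S_2$.
\end{lem}

The next two lemmas are essentially contained in \cite{KR3} and \cite{GW1}. We include the proofs because the dependence of the constants matters.

\begin{lem}\label{osc}
There is a universal constant $C_*$ such that every solution of \eqref{NSR} satisfies, for each $\rho\ge\max\{R_0,1/\lambda\}$,
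$$
|\ue(z)-\lambda\ee_1|\le C_*\delta\quad\mbox{for }|z|\ge4\rho,\qquad\mbox{where }\ \delta=\|\nabla\ue\|_{L^2(\R^2\setminus B_\rho)} .
$$
\end{lem}

\begin{proof}
Lemma \ref{basic} with $r_2=R$ gives $|\bar\ue(r)-\lambda\ee_1|\le C\delta$ for $r\ge\rho$. Let $4\rho\le|z|<R$ and $h=\min\{|z|/2,R-|z|\}$. Let $\mathbf a$ be the mean of $\ue$ over $\partial B_h(z)$. By Lemma \ref{basic}, $|\ue(z)-\mathbf a|\le C\delta$.

If $h=|z|/2$, the Poincar\'e and trace inequalities in $\{|z|/4<|\xi|<2|z|\}$ give $|\mathbf a-\bar\ue(|z|)|\le C\delta$. Otherwise $\ue=\lambda\ee_1$ on a disk of radius $h/4$ inside $B_{3h/2}(z)\subset\R^2\setminus B_\rho$, and the same inequalities give $|\mathbf a-\lambda\ee_1|\le C\delta$.
\end{proof}

\begin{lem}\label{unif}
Let $0<\lambda_-\le\lambda\le\lambda_+$. For large $R$, every solution of \eqref{NSR} satisfies
\begin{gather}
D(\ue)\le C,\qquad|\ue|\le M,\qquad\int_{\Omega_{3R/4}}(1+|z|)\,|\nabla\omega|^2\le C,\label{u1}\\
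|\omega(z)|\le C|z|^{-3/4}\qquad\mbox{for }\ 2R_0\le|z|\le\tfrac58R,\label{u2}
\end{gather}
where $C$ and $M$ depend only on $\Omega$ and $\lambda_\pm$. On bounded subsets of $\overline\Omega$, all derivatives of $\ue$ are bounded in the same way.
\end{lem}

\begin{proof}
The bound for $D(\ue)$ is Leray's estimate, which is uniform for $\lambda\le\lambda_+$ (see \cite{G}). The local bounds follow from it by elliptic regularity. Together with Lemma \ref{osc} they give $|\ue|\le M$.

By \eqref{Ber}$_2$, $2\int\eta|\nabla\omega|^2=\int\omega^2(\Delta\eta+\ue\cdot\nabla\eta)$ for $\eta\in C_0^\infty(\Omega_R)$. Choose $\eta\ge0$ with $\eta=|z|$ for $2R_0\le|z|\le\frac34R$ and $|\nabla\eta|+|\Delta\eta|\le C$. This yields the last bound in \eqref{u1}.

Consequently each of the intervals $(r/2,r)$ and $(r,6r/5)$ contains the radius of a circle on which $\int\omega^2ds\le C/r$ and $\int|\nabla\omega|^2ds\le C/r^2$. On these circles $\omega^2\le Cr^{-3/2}$. The maximum principle for $\omega$ gives \eqref{u2}.
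\end{proof}

The eddy flux measures the failure of the maximum principle for $\psi$. For a bounded open set $G$ and a continuous function $f$ put
$$
d(f,G)=\max\Bigl\{\max_{\overline G}f-\max_{\partial G}f,\ \min_{\partial G}f-\min_{\overline G}f\Bigr\} .
$$

\begin{lem}\label{eddy}
Let $\ue$ solve \eqref{NS} or \eqref{NSR}.
\begin{itemize}
\item[\rm(a)] $H(\ue)=\sup_Gd(\psi,G)$. If all closed streamlines lie in $B_\rho$, the supremum may be taken over $G\subset B_\rho$ only.
\item[\rm(b)] If $|\ue-\lambda\ee_1|\le\lambda/2$ outside $B_\rho$, then all closed streamlines lie in $B_{4\rho}$.
\item[\rm(c)] If $\ue$ solves \eqref{NSR} and has no zeros outside $B_\rho$, then $H(\ue)\le2\rho\sup|\ue|$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Taking for $G$ the interiors of closed streamlines, we get $H\le\sup d$. Conversely, let $z\in G$ and $\psi(z)>c>\max_{\partial G}\psi$, where $c$ is a regular value. The component of $\{\psi>c\}$ containing $z$ lies in $G$, and its outer boundary is a closed streamline enclosing $z$. So $H\ge\psi(z)-c$. Minima are treated in the same way.

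(b) At the leftmost and rightmost points of a closed streamline we have $u_1=0$, so these points lie in $B_\rho$. Hence $|x|\le\rho$ on the whole curve. Its arcs outside $B_\rho$ are graphs over the $x$-axis with slope at most one, so $|y|\le3\rho$.

(c) A loop outside $B_\rho$ can be deformed, without meeting zeros of $\ue$, into the region where $\ue=\lambda\ee_1$. Hence the index of $\ue$ along it is zero. A closed streamline has index one, so it meets $B_\rho$. In the region that it encloses, the extreme values of $\psi$ are attained on the streamline or at zeros of $\ue$. All these values are therefore taken in $B_\rho$, where $|\psi|\le\rho\sup|\ue|$.
\end{proof}

\section{Proof of the main Theorem \ref{T1}}

By Lemma \ref{unif}, $\ue_k\to\ue$ with all derivatives on bounded subsets of $\overline\Omega$. In particular the forces converge: $\FF_k\to\FF$. By Lemma \ref{force},
\begin{equation}\label{Dk}
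D(\ue_k)\to\FF\cdot\lambda\ee_1 .
\end{equation}
We always take $k$ large, and the constants $C$ do not depend on $k$. The proof is divided into eight steps.

\medskip
{\sc Step 1. The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii)$\Rightarrow$(iv).} If (i) holds, Lemma \ref{force} and \eqref{Dk} give $D(\ue_k)\to D(\ue)$. Hence $\nabla\ue_k\to\nabla\ue$ in $L^2(\R^2)$. By Lemma \ref{osc}, $\ue_k(z)-\lambda_k\ee_1\to\mathbf0$ as $|z|\to\infty$, uniformly in $k$. This proves (ii).

If (ii) holds, then $\ue_\infty=\lambda\ee_1$, because $\ue_k=\lambda_k\ee_1$ near infinity. Therefore $|\ue_k-\lambda_k\ee_1|\le\lambda_k/2$ and $|\ue-\lambda\ee_1|\le\lambda/2$ outside a fixed disk $B_\rho$. This gives (iii). By Lemma \ref{eddy}(a,b), it also gives the last assertion of the theorem, since $|H(\ue_k)-H(\ue)|\le2\sup_{B_{4\rho}}|\psi_k-\psi|$. Finally, (iii) implies (iv) by Lemma \ref{eddy}(c).

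It remains to derive (i) from (iv). From now on we assume that
\begin{equation}\label{HN}
H(\ue_k)\le N\qquad\mbox{for all }k .
\end{equation}

\medskip
{\sc Step 2. The blow-down limit.} Put
$$
\ve_k(\xi)=\ue_k(R_k\xi),\qquad\Psi_k(\xi)=R_k^{-1}\psi_k(R_k\xi),\qquad\varpi_k=\Delta\Psi_k .
$$
By \eqref{u1}, along a subsequence $\ve_k\to\ve$ weakly in $W^{1,2}(B_2)$ and strongly in $L^2(B_2)$, and $\Psi_k\to\Psi$ uniformly in $B_2$. Here $|\ve|\le M$, $\nabla\Psi=\ve^\perp$ and $\Psi(0)=0$. Outside $B_1$ we have $\ve=\lambda\ee_1$ and $\Psi=\lambda y+b$ with a constant $b$.

The equation $\div(\varpi_k\ve_k)=R_k^{-1}\Delta\varpi_k$ passes to the limit. With $\varpi=\Delta\Psi\in L^2$ we get
\begin{equation}\label{Eu}
\div(\varpi\ve)=0\qquad\mbox{in }B_1\setminus\{0\} .
\end{equation}
By Lemma \ref{eddy}(a) and \eqref{HN}, $d(\Psi_k,G)\le N/R_k$. Therefore $d(\Psi,G)=0$ for every open $G\subset B_2$: the function $\Psi$ satisfies both the maximum and the minimum principle. In particular $|\Psi-b|\le\lambda$ in $B_1$.

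Apply Lemma \ref{MS} to $\Psi$, for almost every $c$ with $|c-b|<\lambda$. The level set contains no closed curve, for $\Psi$ would be equal to $c$ inside it. It meets $S_2$ in exactly two points. Hence it is a single simple $C^1$ arc $\Gamma_c$, whose part outside $B_1$ consists of two horizontal segments.

\medskip
{\sc Step 3. The limit is constant.} We claim that $\ve\equiv\lambda\ee_1$. We use the coarea formula
\begin{equation}\label{coarea}
\int_\R dc\int_{\{\Psi=c\}\cap B_2}f\,ds=\int_{B_2}f\,|\ve| .
\end{equation}
Apply it to $f=|\ve^\e-\ve|+|\nabla\ve^\e-\nabla\ve|$, where $\ve^\e$ are mollifications of $\ve$. It follows that for almost every $c$ the field $\ve$ is absolutely continuous on $\Gamma_c$ and tangent to it, and that $\partial_s\ve$ is given by the chain rule.

Next apply \eqref{coarea} to the indicator of $\{\ve=\mathbf0\}$, and to the function $|\nabla\ve|/|\ve|$ on $\{\ve\ne\mathbf0\}$. We find that $|\partial_s\ve|/|\ve|\in L^1(\Gamma_c)$ for almost every $c$. By Gronwall's lemma $\ve$ does not vanish on $\Gamma_c$. So $\boldsymbol\tau=\ve/|\ve|=(\cos\theta,\sin\theta)$ is the unit tangent of $\Gamma_c$, and $\theta$ is absolutely continuous on $\Gamma_c$.

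The arc $\Gamma_c$ is simple and coincides with a horizontal line outside $B_1$. Close it by a large loop above the disk and apply the theorem of turning tangents. This gives
\begin{equation}\label{turn}
\int_{\Gamma_c\cap B_1}\partial_s\theta\,ds=0 .
\end{equation}

Now test \eqref{Eu} with $g(\Psi)\phi$, where $g\in C^1(\R)$ and $\phi\in C^1_0(B_1\setminus\{0\})$. Since $\ve\cdot\nabla\Psi=0$, formula \eqref{coarea} gives
$$
\int g(c)\int_{\Gamma_c}\varpi\,\partial_s\phi\,ds\,dc=0 .
$$
Let $g$ be arbitrary and let $\phi$ run through a countable dense set. We conclude that
\begin{equation}\label{const}
\varpi\mbox{ is constant on }\Gamma_c\cap B_1\mbox{ for almost every }c .
\end{equation}

On the set $\{\ve\ne\mathbf0\}$ we have the algebraic identity
\begin{equation}\label{alg}
|(\boldsymbol\tau\cdot\nabla)\ve|^2=-\det\nabla\ve-\varpi\,\boldsymbol\tau^\perp\cdot(\boldsymbol\tau\cdot\nabla)\ve .
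\end{equation}
Indeed, in coordinates where $\boldsymbol\tau=\ee_1$ at the given point, $\partial_2v_2=-\partial_1v_1$ and $\partial_2v_1=\varpi+\partial_1v_2$. Thus $\det\nabla\ve=-(\partial_1v_1)^2-(\partial_1v_2)^2-\varpi\,\partial_1v_2$.

Integrate \eqref{alg} over $B_1\cap\{\ve\ne\mathbf0\}$. The determinant contributes zero, because $\nabla\ve=0$ almost everywhere on $\{\ve=\mathbf0\}$ and $\ve-\lambda\ee_1\in W^{1,2}_0(B_1)$. On $\Gamma_c$ we have $\boldsymbol\tau^\perp\cdot\partial_s\ve=|\ve|\,\partial_s\theta$. So \eqref{coarea}, \eqref{turn} and \eqref{const} give
$$
\int_{B_1\cap\{\ve\ne\mathbf0\}}|(\boldsymbol\tau\cdot\nabla)\ve|^2=-\int dc\int_{\Gamma_c\cap B_1}\varpi\,\partial_s\theta\,ds=0 .
$$
Hence $\ve=\lambda\ee_1$ on almost every $\Gamma_c$. By \eqref{coarea}, $\ve$ takes only the values $\mathbf0$ and $\lambda\ee_1$ almost everywhere. Since $\ve\in W^{1,2}(B_2)$, the claim follows.

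The limit does not depend on the subsequence, so for the whole sequence
\begin{equation}\label{blow}
\ve_k\rightharpoonup\lambda\ee_1\ \mbox{ in }W^{1,2}(B_2),\qquad\Psi_k\to\lambda y\ \mbox{ uniformly in }B_2 .
\end{equation}
In Steps 4--7 we drop the index $k$ from $\ue_k,\psi_k,\omega_k,\Phi_k$ and $R_k$.

\medskip
{\sc Step 4. Good levels.} Let $2\le r\le\frac58R$, and let $I\subset\R$ be an interval of length $W$. We claim that for a set of $c\in I$ of positive measure
\begin{equation}\label{good}
\int_{\{\psi=c\}\cap\Omega_r}|\nabla\omega|\,ds\le C\Bigl(\frac{\log r}W\Bigr)^{1/2} .
\end{equation}
Let $g$ be the primitive of the indicator of $I$ with $0\le g\le W$. Put $\eta(z)=\chi(|z|/r)/(1+|z|)$, where $\chi\ge0$ is a fixed cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Integration by parts over $\R^2$ gives
\begin{align*}
\int_{\{\psi\in I\}}\eta|\ue|^2&=-\int g(\psi)\,(\eta\,\Delta\psi+\nabla\eta\cdot\nabla\psi)\\
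&\le W\bigl(\|\eta\|_{L^2}\|\Delta\psi\|_{L^2}+M\|\nabla\eta\|_{L^1}\bigr)\le CW\log r .
\end{align*}
By the coarea formula, the Cauchy--Schwarz inequality and \eqref{u1},
$$
\int_Idc\int_{\{\psi=c\}\cap\Omega_r}|\nabla\omega|\,ds=\int_{\{\psi\in I\}\cap\Omega_r}|\ue||\nabla\omega|\le C(W\log r)^{1/2},
$$
and \eqref{good} follows. By \eqref{Ber}$_1$, the right-hand side of \eqref{good} bounds the variation of $\Phi$ along any arc of $\{\psi=c\}$ in $\Omega_r$.

\medskip
{\sc Step 5. A good outer circle.} By \eqref{u1} and \eqref{blow} we can choose $R^*\in(\frac12R,\frac58R)$ such that
\begin{equation}\label{circ}
\int_{S_{R^*}}\bigl(|\nabla\ue|^2+|\nabla\omega|^2\bigr)ds\le\frac CR,\qquad\frac1R\int_{S_{R^*}}|\ue-\lambda\ee_1|^2ds\to0 .
\end{equation}
By interpolation, $\ue-\lambda\ee_1\to\mathbf0$ uniformly on $S_{R^*}$. Hence $|\partial_s\psi|\ge\lambda/2$ on the two arcs of $S_{R^*}$ where $|y|\le R^*/2$. Moreover $\psi=\lambda y+o(R)$ by \eqref{blow}.

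Therefore, for $h\le\lambda R^*/4$, the set $S_{R^*}\cap\{|\psi|\le h\}$ consists of two arcs of length at most $4h/\lambda$. The function $\psi$ maps each of them bijectively onto $[-h,h]$. By \eqref{Ber}$_1$ and \eqref{circ}, the oscillation of $\Phi$ on each arc is at most $C(h/R)^{1/2}$.

Take a regular value $c\in(0,R^{1/3})$ satisfying \eqref{good} with $r=R^*$ and $W=R^{1/3}$. The level set $\{\psi=c\}$ meets $S_{R^*}$ in exactly two points, transversally, so it joins them inside $B_{R^*}$. The values of $\Phi$ at these two points differ by at most $CR^{-1/7}$. Let $\Phi^*$ be one of these values. We have shown that, for $R^{1/3}\le h\le\lambda R^*/4$,
\begin{equation}\label{outer}
|\Phi-\Phi^*|\le C\bigl((h/R)^{1/2}+R^{-1/7}\bigr)\qquad\mbox{on }S_{R^*}\cap\{|\psi|\le h\} .
\end{equation}

\medskip
{\sc Step 6. From one scale to the next.} Put $\rho_1=\max\{N^3,4R_0\}$. Let $\rho_1\le r=|z|<R^*$ and $r'=\min\{2r,R^*\}$. We claim that there is a point $z'\in S_{r'}$ with
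\begin{equation}\label{step}
|\psi(z')-\psi(z)|\le3r^{1/3},\qquad|\Phi(z')-\Phi(z)|\le Cr^{-1/7} .
\end{equation}

For a unit vector $\ee$ with $\ee\cdot z\ge0$, let $J_\ee$ be the segment from $z$ to $S_{r'}$ in the direction $\ee$. It lies in the annulus $A=\{r\le|\xi|\le r'\}$. Equation \eqref{Ber}$_2$ is linear in $\omega$, has a bounded drift, and is satisfied by constants. So interior estimates and \eqref{u1} give
$$
\|\nabla\omega\|_{L^\infty(B_1(z))}\le C\|\nabla\omega\|_{L^2(B_2(z))}\le Cr^{-1/2} .
$$
Also $\|\nabla\omega\|_{L^2(A)}\le Cr^{-1/2}$. In polar coordinates centered at $z$ we get
$$
\int_{\ee\cdot z\ge0}d\ee\int_{J_\ee}|\nabla\omega|\,ds\le\int_A\frac{|\nabla\omega(\xi)|}{|\xi-z|}\,d\xi\le Cr^{-1/2}(\log r)^{1/2} .
$$
Fix a segment $J=J_\ee$ on which $\int_J|\nabla\omega|\,ds\le Cr^{-1/2}(\log r)^{1/2}$.

Put $W=r^{1/3}$, so that $W\ge N$. By \eqref{Ber}$_1$, the function $\gamma=\Phi-(\psi-\psi(z))\,\omega$, introduced in \cite{A}, satisfies
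$$
\nabla\gamma=-\nabla^\perp\omega-(\psi-\psi(z))\nabla\omega .
$$
Hence, on any initial part of $J$ on which $|\psi-\psi(z)|\le3W$, we have by \eqref{u2}
\begin{equation}\label{seg}
|\Phi-\Phi(z)|\le3W\max_J|\omega|+(1+3W)\int_J|\nabla\omega|\,ds\le Cr^{-1/7} .
\end{equation}
If $|\psi-\psi(z)|\le3W$ on the whole of $J$, we take for $z'$ the endpoint of $J$.

Otherwise let $\zeta$ be the first point of $J$ at which $|\psi(\zeta)-\psi(z)|=3W$. Let $I$ be the open middle third of the interval between $\psi(z)$ and $\psi(\zeta)$. Choose $c\in I$ that satisfies \eqref{good} in $\Omega_{r'}$ and is a regular value both of $\psi$ and of its restriction to $[z,\zeta]$. The segment $[z,\zeta]$ crosses $\{\psi=c\}$ transversally an odd number of times. So it crosses some component $\Gamma$ of this level set an odd number of times.

If $\Gamma$ were closed, it would enclose one of the points $z,\zeta$. But $|\psi-c|>W\ge N$ at both of them, contrary to \eqref{HN}. Thus $\Gamma$ is unbounded. We go from $z$ along $J$ to a point of $\Gamma$, and then along $\Gamma$ until we first reach $S_{r'}$, at a point $z'$. The function $\Phi$ changes by at most $Cr^{-1/7}$ on the first part, by \eqref{seg}. It changes by at most $Cr^{-1/6}(\log r)^{1/2}\le Cr^{-1/7}$ on the second part, by \eqref{good}. Since $\psi(z')=c$, this proves \eqref{step}.

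\medskip
{\sc Step 7. The Bernoulli pressure on all intermediate circles.} Start from a point $z$ with $|z|=r\ge\rho_1$, and iterate \eqref{step} until the circle $S_{R^*}$ is reached. Summing two geometric series, we obtain a point $z^*\in S_{R^*}$ with
$$
|\Phi(z^*)-\Phi(z)|\le Cr^{-1/7},\qquad|\psi(z^*)|\le h:=Mr+CR^{1/3} .
$$
There is $\e_0>0$, independent of $k$, such that $h\le\lambda R^*/4$ whenever $r\le\e_0R$. Then \eqref{outer} applies at $z^*$. Together with \eqref{u2} it gives
\begin{equation}\label{main}
|\Phi(z)-\Phi^*|+|\omega(z)|\le C\Bigl(|z|^{-1/7}+\bigl(|z|/R\bigr)^{1/2}\Bigr),\qquad\rho_1\le|z|\le\e_0R .
\end{equation}

\medskip
{\sc Step 8. The limit at infinity.} Let $\partial=\frac12(\partial_1-i\partial_2)$, $\bar\partial=\frac12(\partial_1+i\partial_2)$ and $w_k=u_{k1}-iu_{k2}$. Then $\bar\partial w_k=\frac i2\omega_k$, and \eqref{Ber}$_1$ reads $2\partial\Phi_k=2i\partial\omega_k-i\omega_kw_k$. Therefore
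$$
\bar\partial(w_k^2)=\partial G_k,\qquad G_k=-2(\Phi_k-\Phi_k^*-i\omega_k) .
$$
In polar coordinates $(r,\vartheta)$ this equation becomes
$$
\Bigl(\partial_r+\frac ir\partial_\vartheta\Bigr)w_k^2=e^{-2i\vartheta}\Bigl(\partial_r-\frac ir\partial_\vartheta\Bigr)G_k .
$$
Let $m_k(r)$ and $g_k(r)$ be the mean values over $S_r$ of $w_k^2$ and of $e^{-2i\vartheta}G_k$. Averaging in $\vartheta$ gives
$$
m_k'=g_k'+\frac2r\,g_k .
$$
Fix $\e\in(0,\e_0)$ and $r\ge\rho_1$. Integrate from $r$ to $\e R_k$ and use \eqref{main}:
$$
|m_k(\e R_k)-m_k(r)|\le C\bigl(r^{-1/7}+\e^{1/2}\bigr) .
$$
By \eqref{blow} and the compactness of the trace operator, $m_k(\e R_k)\to\lambda^2$. Now let $k\to\infty$, then $r\to\infty$, and then $\e\to0$. Since $\ue$ tends uniformly to $\ue_\infty$ \cite{KPR1}, we obtain $(u_{\infty1}-iu_{\infty2})^2=\lambda^2$. That is, $\ue_\infty=\pm\lambda\ee_1$.

In particular $\ue_\infty\ne\mathbf0$, so $\FF\cdot\ue_\infty=D(\ue)>0$ by Lemma \ref{force}. On the other hand, $\FF\cdot\ee_1\ge0$ by \eqref{Dk}. Hence $\ue_\infty=\lambda\ee_1$, and Theorem \ref{T1} is proved. \qed

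\medskip
{\bf Proof of Corollary \ref{C1}.} Put $c_*=(2C_*)^{-2}$, with $C_*$ from Lemma \ref{osc}, and let $D_*=\lim D(\ue_k)-D(\ue)$. If $D_*<c_*\lambda^2$, then $\int_{|z|>\rho}|\nabla\ue_k|^2<c_*\lambda^2$ for some large $\rho$ and all large $k$. By Lemma \ref{osc}, these $\ue_k$ have no zeros outside $B_{4\rho}$. So $\ue_\infty=\lambda\ee_1$ by Theorem \ref{T1}.

Suppose that $D_*\ge c_*\lambda^2$. By \eqref{Dk} and Lemma \ref{force}, the quantity $\FF\cdot(\lambda\ee_1-\ue_\infty)$ equals $D_*$ if $\ue_\infty\ne\mathbf0$, and equals $D_*+D(\ue)$ if $\ue_\infty=\mathbf0$. In both cases it is at least $c_*\lambda^2$. \qed

\section{Proof of Theorem \ref{T2}}

Let $\ue^1$ be the Finn--Smith solution at $\lambda=\lambda_1$. Put $f(\lambda,\ue)=\lambda+H(\ue)$ and fix $N>f(\lambda_1,\ue^1)$.

\medskip
{\sc Step 1. Continua in bounded domains.} For $R=k$, problem \eqref{NSR} is a fixed point equation for a completely continuous operator depending on $\lambda\ge0$. Its solutions are a priori bounded for $\lambda\le N$, and at $\lambda=0$ its Leray--Schauder degree equals one (see \cite{L,G}). By the continuation principle \cite{LS}, there is a compact connected set $\mathcal K_k$ of solutions $(\lambda,\ue)$ with $\lambda_1\le\lambda\le N$ that meets both $\{\lambda=\lambda_1\}$ and $\{\lambda=N\}$. By elliptic regularity, $\mathcal K_k$ is compact and connected in $\R\times X$ as well. All closed streamlines of these solutions lie in $B_k$, so $f$ is continuous on $\mathcal K_k$ by Lemma \ref{eddy}(a).

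Choose a point $(\lambda_1,\ue_k^1)\in\mathcal K_k$. By \eqref{small} and Theorem \ref{T1}, $\ue_k^1\to\ue^1$ in $X$ and $H(\ue_k^1)\to H(\ue^1)$. So $f(\lambda_1,\ue_k^1)<N$ for large $k$, whereas $f\ge N$ at $\lambda=N$.

Let $\mathcal K_k'$ be the component of $\mathcal K_k\cap\{f\le N\}$ that contains $(\lambda_1,\ue_k^1)$. In a continuum, every component of a proper closed subset meets the boundary of that subset \cite[Chapter I]{W}. Hence $\mathcal K'_k$ contains a point at which $f=N$. (This is also clear if $f\le N$ on all of $\mathcal K_k$.)

\medskip
{\sc Step 2. Passage to the limit.} Take any points $(\lambda_j,\ue_j)\in\mathcal K'_{k_j}$ with $k_j\to\infty$. Along a subsequence $\lambda_j\to\lambda\in[\lambda_1,N]$, and the $\ue_j$ converge weakly by Lemma \ref{unif}. Since $H(\ue_j)\le N$, Theorem \ref{T1} shows that this subsequence converges in $\R\times X$ to a solution of \eqref{NS}, and that the values of $f$ converge.

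Thus $\bigcup_k\mathcal K_k'$ is relatively compact. The lower limit of the connected sets $\mathcal K'_k$ contains $(\lambda_1,\ue^1)$. Hence their upper limit $\mathcal C_N$ is connected \cite[Chapter I]{W}. It consists of solutions of \eqref{NS}, contains $(\lambda_1,\ue^1)$, and contains a point at which $f=N$.

\medskip
{\sc Step 3. Conclusion.} The union $\mathcal C$ of the sets $\mathcal C_N$ over all $N>f(\lambda_1,\ue^1)$ is connected, and $f$ takes every such value $N$ on it. The projection of $\mathcal C$ to the $\lambda$-axis is an interval containing $\lambda_1$. Together with \eqref{small}, this gives the solvability of \eqref{NS} for $0<\lambda<\lambda^*$.

If $\lambda^*<\infty$, then $H$ is unbounded on $\mathcal C$. All flows in $\mathcal C$ are uniform limits of solutions of \eqref{NSR} with $\lambda_1\le\lambda\le\lambda^*+1$. By Lemma \ref{unif} they satisfy $|\ue|\le M$ with one constant $M$. If a closed streamline $\Gamma$ encloses a point $z$ with $|\psi(z)-\psi|_\Gamma|=h$, it therefore encloses the disk $B_{h/M}(z)$. Since $h$ can be arbitrarily large, alternative (b) holds. \qed

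\end{document}
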